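\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\pD}[1]{{}^{#1}D^{\leq 0}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
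\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{numero}[theorem]{}

\begin{document}
\title[Flops over double points]{Flops over double points in every relative dimension\\
{\tiny with a criterion for flops of relative dimension two}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van den Bergh proved that a flop over a variety with canonical double points induces a
derived equivalence, provided that the contraction has relative dimension one.

We remove the hypothesis on the relative dimension. Hence the Bondal--Orlov conjecture
holds for every flop over double points, including flops which carry no tilting object.

The equivalence shifts the perversity by one. In relative dimension two it is given by the
fibre product, and it identifies Fiorot's two hearts of perverse coherent sheaves.

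For singularities of arbitrary multiplicity and relative dimension two, we show that a
reduced Cohen--Macaulay fibre product induces an equivalence exactly when its fundamental
cycle satisfies one identity.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section*{Introduction}

Bondal and Orlov \cite{BO} conjectured that two smooth varieties related by a flop
$Y\xrightarrow{f}X\xleftarrow{f^+}Y^+$ have equivalent derived categories. In \cite{Br2}
Bridgeland proved this for threefolds, by means of the categories ${}^{p}\Per(Y/X)$ of
perverse coherent sheaves. Chen \cite{Ch} and Kawamata \cite{Ka1} extended the result to
terminal threefolds, and Chen identified the kernel with the structure sheaf of
$Y\times_XY^+$.

In \cite{VdB} Van den Bergh treated varieties of any dimension under two hypotheses: $X$ has
canonical hypersurface singularities of multiplicity two, and the fibres of $f$ have
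dimension at most one. Both hold for flops of smooth threefolds. He constructed tilting
bundles on the two sides, and obtained a derived equivalence which restricts to
${}^{-1}\Per(Y/X)\simeq{}^{0}\Per(Y^+/X)$.

For larger fibres the known results require some additional structure, such as a toric
structure (see \cite{Ka2}), a symplectic form \cite{Kal} or a suitable presentation as a
quotient \cite{HL}. Further flops have been treated one at a time, by constructing tilting
bundles \cite{Ha,DHKR}. The companion conjecture for inequalities between canonical divisors
has recently been disproved \cite{ZZ}.

Two works aim at extending Bridgeland's theory itself. Toda and Uehara \cite{TU} constructed
tilting bundles in relative dimension two under a vanishing hypothesis. Fiorot
\cite[\S7]{Fi} defined classes $\cT_0$ and $\cT_{-1}$ in any relative dimension $n$, and
proved for $n=2$ that they are $n$-tilting torsion classes. She proposed to compare the
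resulting hearts on the two sides of a flop as a way to the Bondal--Orlov conjecture.

\bigskip
We prove three results.

\subsection{}
\emph{Van den Bergh's derived equivalence exists with no hypothesis on the fibres}
(Theorem~\ref{T:main}). Let $X$ have canonical singularities which are hypersurfaces of
multiplicity at most two, and let $f:Y\to X$ be a small projective birational morphism with
$Y$ normal. Then there is a canonical equivalence
\[
\Phi: D^b(Y)\xrightarrow{\ \simeq\ }D^b(Y^+),
\]
which is the identity away from the exceptional loci. Thus the Bondal--Orlov conjecture holds
for all flops over double points, whatever their dimension and relative dimension.

Every relative dimension occurs (Example~\ref{E:quadric}). The theorem also covers flops
which are out of reach of tilting theory: in Example~\ref{E:GM} one fibre is a
Gushel--Mukai threefold, and $Y$ has no tilting object.

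\subsection{}
\emph{The equivalence shifts the perversity by one.} We introduce classes $\pD{p}(Y/X)$,
which for $p=0,-1$ are Fiorot's aisles whenever those are defined, and we prove that $\Phi$
takes $\pD{p}(Y/X)$ onto $\pD{p+1}(Y^+/X)$. In relative dimension two, hence for all fourfold
flops over double points, the kernel of $\Phi^{-1}$ is $\cO_{Y\times_XY^+}$ and
\[
{}^{-1}\Per(Y/X)\simeq{}^{0}\Per(Y^+/X)
\]
(Corollary~\ref{C:hearts}). For double points this is the comparison proposed in \cite{Fi},
and it holds already at the level of abelian categories.

\subsection{}
\emph{In relative dimension two we obtain a criterion valid for any multiplicity}
(Theorem~\ref{T:two}). Let $Y$ and $Y^+$ be smooth, and suppose that $Z=Y\times_XY^+$ is
reduced and Cohen--Macaulay. Then $\cO_Z$ induces an equivalence if and only if the cycle
$[Z]^t\circ[Z]$ is the diagonal. This identity is automatic when two-dimensional fibres occur
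only over a subset of codimension at least five.

\medskip
These results fall short of the full Bondal--Orlov conjecture: for multiplicity at least
three we have only the criterion above. We do not address Fiorot's conjecture that $\cT_0$
and $\cT_{-1}$ are $n$-tilting for $n>2$, and Theorem~\ref{T:main} does not depend on it.

\medskip
Our starting point is Koll\'ar's construction of flops \cite{Ko}, which is also used in
\cite{Ka1,VdB}. \'Etale locally $X$ is a double cover of a smooth variety $B$, and $Y^+$ is
the conjugate of $Y$ by the covering involution $\sigma$. The resulting isomorphisms
$Y\cong Y^+$ lie over $\sigma$ and depend on choices, so they do not compare the two sides
over $X$. We correct them by the functor $\fib(g^*g_*\to\id)$, where $g:Y\to B$, which turns
out to be an autoequivalence lying over $\sigma$. The behaviour of the corrected functors on
the classes $\pD{p}$ determines them uniquely, and therefore they glue.

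Up to a shift, $\fib(g^*g_*\to\id)$ is a twist around a spherical functor in the sense of
\cite{AL}. For a \emph{finite} double cover it is known that this twist recovers the
covering involution, see \cite{Ad}. Donovan \cite{Do} attached a different spherical functor
to a crepant contraction, using an embedding of $X$ as a divisor in a smooth variety, and
obtained a derived symmetry of $Y$; see also \cite{BB} for relative dimension one. The
dimension count in Section~\ref{S:two} is modelled on \cite{BKR}.

\medskip
\noindent{\it Conventions.} Varieties are quasi-projective over $\bC$. We denote by $D(Y)$ the
unbounded derived category of quasi-coherent sheaves, and by $D^b(Y)$ the subcategory of
complexes with bounded coherent cohomology. We regard them as stable $\infty$-categories, so
that cones and fibres of natural transformations are defined. The functors $f_*$, $f^*$, $f^!$
and $\otimes$ are derived. A birational morphism is \emph{small} if its exceptional locus has
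codimension at least two. Generalities on integral kernels are collected in
Appendix~\ref{A:kernels}.

\section{Perverse aisles}\label{S:aisles}

\begin{numero}{\bf Assumptions.}\label{Ass1}
In this section $f:Y\to X$ is a projective morphism of varieties with $f_*\cO_Y=\cO_X$, whose
fibres have dimension at most $n$, where $n\geq1$.

By the projection formula $f^*$ is fully faithful. Put $\cN_Y=\{N\in D(Y)\mid f_*N=0\}$,
which is the right orthogonal of $f^*D(X)$. Every $E\in D(Y)$ fits in a distinguished
triangle
\begin{equation}\label{E:sod}
f^*f_*E\longrightarrow E\longrightarrow \nu(E)\xrightarrow{+}\,,\qquad \nu(E)\in\cN_Y .
\end{equation}
Up to isomorphism this is the only triangle with middle term $E$ whose outer terms lie in
$f^*D(X)$ and in $\cN_Y$ respectively.
\end{numero}

\begin{definition}
For $p\in\bZ$ we put
\[
\pD{p}(Y/X)=\{E\in D(Y)\mid f_*E\in D^{\leq0}(X),\ \nu(E)\in D^{\leq p}(Y)\}.
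\]
\end{definition}

This class is closed under extensions and under the shift $[1]$. By flat base change,
membership can be checked \'etale locally on $X$.

\begin{lemma}\label{L:aisle}
Let $E\in D(Y)$ satisfy $f_*E\in D^{\leq 0}(X)$.
\begin{enumerate}
\item $E\in\pD{0}(Y/X)$ if and only if $E\in D^{\leq0}(Y)$.
\item $E\in\pD{-1}(Y/X)$ if and only if $E\in D^{\leq 0}(Y)$ and $H^0(f^*f_*E)\to H^0(E)$ is
surjective.
\end{enumerate}
In particular $\cO_y\in\pD{-1}(Y/X)$ for every closed point $y\in Y$.
\end{lemma}
\begin{proof}
We have $f^*f_*E\in D^{\leq0}(Y)$, so both statements follow from the cohomology sequence of
\eqref{E:sod}.
\end{proof}

Fiorot's class $\cT_0$ consists of the coherent sheaves with no higher direct images, and
$\cT_{-1}$ consists of those among them which are generated by sections locally over $X$. By
the lemma, $\cT_p=\coh(Y)\cap\pD{p}(Y/X)$ for $p\in\{0,-1\}$. When $\cT_p$ is an $n$-tilting
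torsion class, it cogenerates $\coh(Y)$, and ${}^p\Per(Y/X)$ is by definition the heart of
the $t$-structure on the derived category of $\coh(Y)$ with aisle
\[
\cL_p=D^{\leq-n}\star\cT_p\star\cT_p[1]\star\cdots\star\cT_p[n-1].
\]
Here $\star$ denotes the class of extensions. For $n\leq2$ both classes are $n$-tilting by
\cite[\S7]{Fi}. The $\mathbb{Q}$-factoriality assumed there serves to ensure the resolution
property, which quasi-projective varieties have.

\begin{proposition}\label{P:compare}
Let $p\in\{0,-1\}$ and suppose that $\cT_p$ is an $n$-tilting torsion class. Then
$\cL_p\cap D^b(Y)=\pD{p}(Y/X)\cap D^b(Y)$.
\end{proposition}
\begin{proof}
Each factor of $\cL_p$ is contained in $\pD{p}(Y/X)$, which gives one inclusion.

Let $E$ belong to the right hand side. Since $\cT_p$ cogenerates, $E$ is represented by a
bounded below complex $T^\bullet$ with terms in $\cT_p$. As $E\in D^{\leq0}(Y)$, it is also
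represented by $[\cdots\to T^{-1}\to C]$, where $C=\Ker d^0$. Let $E'$ be the bounded complex
$[\cdots\to T^{-2}\to T^{-1}]$ with $T^{-1}$ placed in degree zero. It lies in
$\pD{p}(Y/X)$, and there is a distinguished triangle $E'\to C\to E\xrightarrow{+}$. Hence
$C\in\cT_p$. So $E$ is a bounded complex of objects of $\cT_p$ in degrees $\leq0$, and it
belongs to the aisle $\cL_p$.
\end{proof}

\section{Double covers}\label{S:double}

\begin{numero}{\bf Assumptions.}\label{Ass2}
In this section $B$ is a smooth affine variety of dimension $d$, and
$X=\{t^2=b\}\subset B\times\bA^1$ is a variety, where $b\in\Gamma(B,\cO_B)$. We denote by
$\pi:X\to B$ the projection and by $\sigma$ the involution $t\mapsto-t$. We fix a projective
birational morphism of varieties $f:Y\to X$ such that
\[
f_*\cO_Y=\cO_X\qquad\text{and}\qquad f^!\cO_X\cong\cO_Y .
\]
In particular $Y$ is Gorenstein. Nothing is assumed about the fibres of $f$. We put
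$g=\pi f$ and
\[
S=\fib(g^*g_*\to\id):D(Y)\longrightarrow D(Y),
\]
the fibre of the counit. By construction there is a natural transformation
$\iota:\id[-1]\to S$ with cone $g^*g_*$.
\end{numero}

\begin{lemma}\label{L:S}
The functor $S$ has the following properties.
\begin{enumerate}
\item $Sf^*\cong f^*\sigma^*$ and $f_*S\cong\sigma^*f_*$. In particular $S\cO_Y\cong\cO_Y$.
\item For $N\in\cN_Y$ the map $\iota_N:N[-1]\to SN$ is an isomorphism.
\item $S$ commutes with direct sums and preserves perfect complexes.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The scheme $X\times_BX$ is cut out in $X\times\bA^1$ by $(t-t')(t+t')=0$. Hence there is
an exact sequence
\[
0\longrightarrow\cO_{\Gamma_\sigma}\xrightarrow{\ t-t'\ }\cO_{X\times_BX}
\longrightarrow\cO_{\Delta_X}\longrightarrow0,
\]
where $\Gamma_\sigma$ is the graph of $\sigma$. Since $\pi$ is flat, it follows that
$\fib(\pi^*\pi_*\to\id)\cong\sigma^*$. The counit for $g$ is the composition
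\[
f^*\pi^*\pi_*f_*\longrightarrow f^*f_*\longrightarrow\id .
\]
As $f^*$ is fully faithful, the second arrow becomes an isomorphism when it is precomposed
with $f^*$ or postcomposed with $f_*$. This proves both formulas.

(2) We have $g_*N=\pi_*f_*N=0$.

(3) Both $g_*$ and $g^*$ commute with direct sums. If $E$ is perfect, then $g_*E$ is bounded
and coherent, hence perfect because $B$ is smooth. So $g^*g_*E$ and $SE$ are perfect.
\end{proof}

\begin{theorem}\label{T:local}
The functor $S$ is an autoequivalence of $D(Y)$.
\end{theorem}
\begin{proof}
Call a pair $(E,E')$ \emph{good} if $S$ induces an isomorphism
\[
\RHom(E,E')\longrightarrow\RHom(SE,SE').
\]

{\it Step 1. The pair $(E,N)$ is good for all $E\in D(Y)$ and $N\in\cN_Y$.}
We have $SN\in\cN_Y$, so $\RHom(g^*g_*E,SN)=0$. Therefore composition with $\iota_E$ is an
isomorphism $\RHom(SE,SN)\to\RHom(E[-1],SN)$. By naturality it takes $Su$ to
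$\iota_N\circ u[-1]$. Since $\iota_N$ is invertible, the claim follows.

{\it Step 2. The pair $(E,\cO_Y)$ is good for all $E\in D(Y)$.}
By \eqref{E:sod} we may suppose that $E\in f^*D(X)$ or that $E\in\cN_Y$. In the first case
the claim follows from $Sf^*\cong f^*\sigma^*$, because $f^*$ is fully faithful and
$\sigma^*$ is an equivalence. In the second case both sides vanish. Indeed
$\RHom(N,\cO_Y)\cong\RHom(f_*N,\cO_X)=0$ for every $N\in\cN_Y$, since $\cO_Y\cong f^!\cO_X$.
This applies to $N=E$ and to $N=SE$, and we have $S\cO_Y\cong\cO_Y$.

{\it Step 3. Conclusion.}
As $X$ is affine, $\cO_X$ generates $D(X)$. By \eqref{E:sod}, a localizing subcategory of
$D(Y)$ which contains $\cO_Y$ and $\cN_Y$ is therefore the whole of $D(Y)$.

Let $E$ be perfect. Then $E$ and $SE$ are compact, so the objects $E'$ for which $(E,E')$ is
good form a localizing subcategory. By Steps 1 and 2 it is $D(Y)$. Now fix $E'$. The objects
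$E$ for which $(E,E')$ is good form a localizing subcategory which contains all perfect
complexes, so it is again $D(Y)$. Thus $S$ is fully faithful. Its essential image is then a
localizing subcategory, and it contains $\cO_Y$ and $\cN_Y$ by Lemma~\ref{L:S}.
\end{proof}

Next we describe the kernels. Put
\[
\cP=(g\times g)^*\cO_{\Delta_B},\qquad
Z=\{(y,y')\in Y\times Y\mid f(y)=\sigma f(y')\},
\]
where $Z$ has the scheme structure of a fibre product. The complex $\cP$ is the kernel of
$g^*g_*$. Locally it is a Koszul complex on $d$ functions, and $H^0(\cP)=\cO_{Y\times_BY}$.

\begin{proposition}\label{P:kernel}
The kernels of $S$ and of $S^{-1}$ are bounded and coherent, and both functors preserve
$D^b(Y)$. The kernel $\cK'$ of $S^{-1}$ satisfies
\[
H^0(\cK')\cong\cO_Z,\qquad H^i(\cK')\cong H^i(\cP)\quad\text{for } i\neq0,
\]
and $H^0(\cK')$ is generated by any generator of the $\Gamma(X,\cO_X)$-module
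$H^0(Y\times Y,\cK')$. The complex $\cK'$ is a sheaf if and only if $\dim Y\times_BY=d$.
\end{proposition}
\begin{proof}
The inverse of $S$ is its right adjoint $\cone(\id\to g^!g_*)$. Since $g_*$ preserves perfect
complexes, we have $g^!\cong g^*(-)\otimes g^!\cO_B$ by \cite[\S5]{Ne}. Moreover
$g^!\cO_B\cong f^!\cO_X\cong\cO_Y$. So $g^!\cong g^*$, and the kernels of $S$ and of $S^{-1}$
have the form
\[
\fib(\cP\to\cO_\Delta)\qquad\text{and}\qquad \cK'=\cone(\eta:\cO_\Delta\to\cP).
\]
They are bounded and coherent. The functor $g^*g_*$ takes $D^b(Y)$ to perfect complexes, so
$S$ and $S^{-1}$ preserve $D^b(Y)$.

Put $A=\Gamma(X,\cO_X)$. The derived global sections of $\cO_\Delta$ and of $\cP$ are
respectively $A$ and $A[t']/((t-t')(t+t'))$. The element $s=\eta(1)$ is killed by $t-t'$, so
$s=u\cdot(t+t')$ for some $u\in A$. The cone of $\eta$ on global sections is
$\mathrm{R}\Gamma(S^{-1}\cO_Y)\cong A$, a torsion-free module in degree zero. Hence $u\neq0$,
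and the submodule $A/uA$ generated by $t+t'$ vanishes. Thus $u$ is a unit.

It follows that $H^0(\eta):\cO_\Delta\to\cO_{Y\times_BY}$ has image $(t+t')$, which is the
ideal of $Z$. It is injective, because it is non-zero at the generic point of $\Delta$. This
gives the cohomology sheaves of $\cK'$. The class of $1$ generates both $H^0(\cK')$ and the
free $A$-module $H^0(Y\times Y,\cK')$ of rank one. Finally $Y\times Y$ is Cohen--Macaulay of
dimension $2d$, so the Koszul complex $\cP$ is a sheaf if and only if its support has
dimension $d$.
\end{proof}

\section{Flops over double points}\label{S:flops}

\begin{numero}{\bf Assumptions.}\label{Ass3}
In this section $X$ is a normal variety of dimension $d$ with canonical singularities, and the
complete local ring at each closed point is a hypersurface of multiplicity at most two. We fix
a small projective birational morphism $f:Y\to X$ with $Y$ normal, and an $f$-ample Cartier
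divisor on $Y$, whose image is a Weil divisor $H$ on $X$. We denote by $X^\circ$ the largest
open set over which $f$ is an isomorphism. It contains the smooth locus of $X$, since $f$ is
small.

We have $\omega_Y=f^*\omega_X$, so $Y$ has canonical singularities as well. Canonical
singularities are rational, hence Cohen--Macaulay \cite[\S5.1]{KM}. Therefore
$f_*\cO_Y=\cO_X$ and $f^!\cO_X\cong\cO_Y$.
\end{numero}

\begin{numero}{\bf Charts.}
A \emph{chart} is an \'etale morphism $U\to X$ together with a presentation of $U$ as a double
cover $\{t^2=b\}\subset B\times\bA^1$ of a smooth affine variety $B$. The base change
$f:Y_U\to U$ then satisfies \ref{Ass2}.

Every closed point $x$ lies in the image of a chart. Indeed there are $d$ functions near $x$
which generate an ideal of colength two in $\cO_{X,x}$. They make the henselization
$\cO^h_{X,x}$ a finite free algebra of rank two over $\cO^h_{\bA^d,0}$. After completing the
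square, this algebra is given by an equation $t^2=b$, and the presentation spreads out to an
\'etale neighbourhood $B$ of $0\in\bA^d$.
\end{numero}

The next lemma is due to Koll\'ar \cite{Ko}.

\begin{lemma}\label{L:Kollar}
The flop $f^+:Y^+=\Proj_X\bigoplus_{m\geq0}\cO_X(-mH)\to X$ exists. Over a chart $U$, it is
isomorphic to $\sigma f:Y_U\to U$.
\end{lemma}
\begin{proof}
Since $f$ is small, $Y=\Proj_X\bigoplus_{m\geq0}\cO_X(mH)$. On a chart the divisor
$H+\sigma^*H=\pi^*\pi_*H$ is Cartier, because $B$ is smooth. So, locally on $U$, the algebra
$\bigoplus\cO_U(-mH)$ is isomorphic to $\sigma^*\bigoplus\cO_U(mH)$. In particular it is
finitely generated, and this property is \'etale local.
\end{proof}

In particular $Y^+$ is smooth if $Y$ is, and $f^+$ has the same relative dimension as $f$. On
a chart, the complement of $U^\circ=U\times_XX^\circ$ consists of singular points. Hence it is
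contained in $\{t=0\}$, and $\sigma$ fixes it pointwise. It follows that $f^+$ is an
isomorphism over $X^\circ$.

We use the notion of a kernel over an \'etale $X$-scheme from \ref{A:def}.

\begin{definition}\label{D:flopkernel}
Let $U\to X$ be \'etale. A \emph{flop kernel over $U$} is a kernel $\cK$ over $U$ from $Y$ to
$Y^+$, together with an isomorphism $\alpha:\cO_{Y^+_U}\to\Phi_\cK(\cO_{Y_U})$, such that:
\begin{enumerate}
\item $\cK$ is bounded and coherent, and has a bounded coherent inverse over $U$;
\item over $U^\circ$, the kernel $\cK$ is a line bundle on the diagonal of
$U^\circ\times U^\circ$;
\item an object $E\in D(Y_U)$ supported over a closed point of $U$ lies in $\pD{-1}(Y_U/U)$
if and only if $\Phi_\cK(E)$ lies in $\pD{0}(Y^+_U/U)$.
\end{enumerate}
\end{definition}

By Lemma~\ref{L:app} these conditions are stable under \'etale restriction and can be checked
\'etale locally.

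\begin{lemma}\label{L:exist}
Let $U$ be a chart, and identify $Y^+_U$ with $Y_U$ as in Lemma~\ref{L:Kollar}. The kernel of
$S:D(Y_U)\to D(Y^+_U)$ underlies a flop kernel over $U$. Moreover $f^+_*S\cong f_*$, and
\[
S\bigl(\pD{p}(Y_U/U)\bigr)=\pD{p+1}(Y^+_U/U)\qquad\text{for all } p\in\bZ.
\]
\end{lemma}
\begin{proof}
Since $f^+=\sigma f$, Lemma~\ref{L:S} gives $Sf^*\cong f^{+*}$ and $f^+_*S\cong f_*$. The
first isomorphism provides $\alpha$. The functor $S$ takes the triangle \eqref{E:sod} for $E$
to a triangle with outer terms in $f^{+*}D(U)$ and in $\cN_{Y^+_U}$. Hence
\[
\nu(SE)\cong S\nu(E)\cong\nu(E)[-1].
\]
Together with Theorem~\ref{T:local} this proves the formula for the classes $\pD{p}$, and so
condition (3).

The kernels of $S^{\pm1}$ are bounded and coherent by Proposition~\ref{P:kernel}, and they
are supported on $Y_U\times_BY^+_U$. The set $U^\circ$ is the preimage of an open set
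$B^\circ\subset B$. Over $B^\circ$ both kernels are the structure sheaf of the graph of
$\sigma$, which is the diagonal after our identification. This gives (2). Every point of
$B\setminus B^\circ$ has a single preimage in $U$, so there $Y_U\times_BY^+_U$ and
$Y_U\times_UY^+_U$ have the same points. Thus both are kernels over $U$, which gives (1).
\end{proof}

The next lemma shows that the result does not depend on the chosen double cover.

\begin{lemma}\label{L:unique}
For every \'etale $U\to X$, the space of flop kernels over $U$ is empty or contractible.
\end{lemma}
\begin{proof}
We may suppose that $U$ is connected. To simplify the notation we write $X$, $Y$, $Y^+$ for
$U$, $Y_U$, $Y^+_U$. Let $\cK_1$ and $\cK_2$ be flop kernels. Put $\Theta=\cK_2^{-1}\circ\cK_1$
and $\Psi=\Phi_\Theta$. The complex $\Theta$ is bounded above with coherent cohomology, and
$\Psi$ is an autoequivalence of $D(Y)$ with $\Psi(\cO_Y)\cong\cO_Y$.

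{\it Step 1. For each closed point $y\in Y$ there is a morphism $a:\Psi(\cO_y)\to\cO_y$ which
is bijective on $\Hom(\cO_Y,-)$.}
Put $Q=\Psi(\cO_y)$, which is the derived restriction of $\Theta$ to $\{y\}\times Y$. It is
supported over $f(y)$. By Lemma~\ref{L:aisle} and condition (3) it lies in $\pD{-1}(Y/X)$.
Moreover $\RHom(\cO_Y,Q)\cong\RHom(\cO_Y,\cO_y)=\bC$. By Lemma~\ref{L:aisle}(2) we have
$Q\in D^{\leq0}(Y)$, and a non-zero morphism $s:\cO_Y\to Q$ is surjective on $H^0$.

This holds for every $y$, so $\Theta\in D^{\leq0}(Y\times Y)$ by Nakayama's lemma. Hence
$H^0(Q)$ is the ordinary restriction of $H^0(\Theta)$ to $\{y\}\times Y$. By condition (2)
the support of $H^0(\Theta)$ contains a dense open subset of the diagonal. It is closed, so it
contains $(y,y)$. Thus there is a surjection $H^0(Q)\to\cO_y$, and the induced morphism
$a:Q\to\cO_y$ satisfies $as\neq0$.

{\it Step 2. We have $\Theta\cong\cO_\Delta$.}
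Exchanging $\cK_1$ and $\cK_2$ in Step 1 gives a morphism $a':\Psi^{-1}(\cO_y)\to\cO_y$ which
is bijective on $\Hom(\cO_Y,-)$. Since $\Psi(\cO_Y)\cong\cO_Y$, the morphism
$\Psi(a'):\cO_y\to Q$ has the same property. So $a\circ\Psi(a')$ is a non-zero endomorphism of
$\cO_y$, and $\cO_y$ is a direct summand of $Q$. As $\End(Q)\cong\End(\cO_y)=\bC$, we obtain
$Q\cong\cO_y$.

By Nakayama's lemma and the local criterion for flatness, $\Theta$ is therefore a sheaf, flat
over the first factor, whose fibre over each closed point $y$ is $\cO_y$. It is then a line
bundle on the graph of a morphism $Y\to Y$ which fixes all closed points. Since $Y$ is
reduced, this graph is the diagonal. The line bundle is $\Psi(\cO_Y)\cong\cO_Y$. Hence
$\cK_1\cong\cK_2$.

{\it Step 3. Automorphisms.}
Convolution with the invertible kernel $\cK_1$ gives
$\RHom(\cK_1,\cK_1)\cong\RHom(\cO_\Delta,\cO_\Delta)$. This complex has no negative
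cohomology, and its $H^0$ is $\End(\cO_Y)$. So the space of automorphisms of $\cK_1$ is the
discrete group $\End(\cO_Y)^\times$. Since $\Phi_{\cK_1}$ is fully faithful, this group acts
simply transitively on the discrete space of isomorphisms $\alpha$. Together with Step 2 this
proves the lemma.
\end{proof}

\begin{theorem}\label{T:main}
Under the assumptions \ref{Ass3} there is a unique flop kernel $\cK$ over $X$. The equivalence
$\Phi=\Phi_\cK:D(Y)\to D(Y^+)$ has the following properties.
\begin{enumerate}
\item It restricts to an equivalence $D^b(Y)\simeq D^b(Y^+)$ and to an equivalence between
the categories of perfect complexes. It is the identity over $X^\circ$, and
$f^+_*\Phi\cong f_*$.
\item $\Phi\bigl(\pD{p}(Y/X)\bigr)=\pD{p+1}(Y^+/X)$ for all $p\in\bZ$.
\item The kernel of $\Phi^{-1}$ lies in degrees $\leq0$, and its $H^0$ is
$\cO_{Y^+\times_XY}$. It is a sheaf if and only if $\dim Y\times_XY=d$.
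\end{enumerate}
\end{theorem}
\begin{proof}
Flop kernels satisfy \'etale descent by \ref{A:def} and Lemma~\ref{L:app}. Let $U\to X$ be a
surjective finite disjoint union of charts. By Lemmas~\ref{L:exist} and~\ref{L:unique}, the
space of flop kernels is contractible on each term of the \v Cech nerve of $U\to X$. The limit
of these spaces is contractible, and it is the space of flop kernels over $X$. By
Lemma~\ref{L:unique}, the restriction of $\cK$ to any chart is the kernel of $S$.

(1) An equivalence preserves compact objects, that is, perfect complexes. Boundedness and
coherence can be checked on charts, where Proposition~\ref{P:kernel} applies. Over $X^\circ$
the kernel is a line bundle on the diagonal, and $\alpha$ trivializes it. By
Lemma~\ref{L:exist} the kernel of $f^+_*\Phi$ is, on each chart, the structure sheaf of the
graph of $f$. So it is a line bundle on this graph, which is isomorphic to $Y$. This line
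bundle is trivial over $X^\circ$. As $Y$ is normal and $f$ is small, it is trivial.

(2) The statement is \'etale local on $X$, so it follows from Lemma~\ref{L:exist}.

(3) The isomorphism $\cO_Y\cong\Phi^{-1}(\cO_{Y^+})$ determined by $\alpha$ is a global section
of $\cK^{-1}$. By Proposition~\ref{P:kernel} it generates $H^0(\cK^{-1})$ and identifies it
with $\cO_{Y^+\times_XY}$. By the same proposition, $\cK^{-1}$ is a sheaf if and only if
$\dim Y_U\times_BY_U=d$ for every chart. Since $\sigma$ fixes $U\setminus U^\circ$ pointwise,
this dimension equals $\dim Y_U\times_UY_U$.
\end{proof}

\begin{corollary}\label{C:hearts}
Assume \ref{Ass3}, and let $n\geq1$ be the relative dimension of $f$.
\begin{enumerate}
\item If $\cT_{-1}\subset\coh(Y)$ and $\cT_0\subset\coh(Y^+)$ are $n$-tilting torsion classes,
then $\Phi$ restricts to an equivalence ${}^{-1}\Per(Y/X)\simeq{}^0\Per(Y^+/X)$.
\item If $n\leq2$, and in particular if $d\leq4$, then this equivalence of hearts holds
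unconditionally, and the kernel of $\Phi^{-1}$ is $\cO_{Y^+\times_XY}$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) By Proposition~\ref{P:compare} and Theorem~\ref{T:main}(2), the equivalence
$D^b(Y)\simeq D^b(Y^+)$ matches the two aisles. Hence it matches the two hearts.

(2) The hypothesis of (1) holds by \cite[\S7]{Fi}. The exceptional locus of $f$ has dimension
at most $d-2$, so the complement of the diagonal in $Y\times_XY$ has dimension at most
$d-2+n\leq d$. Now apply Theorem~\ref{T:main}(3).
\end{proof}

\subsection{Examples}
Let $Y$ be smooth with trivial canonical bundle, and let $g:Y\to B$ be a projective morphism
of degree two onto an affine space which contracts no divisor. Let $Y\to X\to B$ be its Stein
factorization. Then $Y\to X$ is small and $K_X$ is trivial, so $X$ is canonical and hence
Cohen--Macaulay. Thus $X$ is a flat double cover of $B$, and \ref{Ass3} holds. The examples
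below are of this form. They are local models: Theorem~\ref{T:main} applies to any contraction
which is \'etale locally isomorphic to one of them, whether or not it has a global involution.

\begin{example}\label{E:quadric}
Let $n\geq2$ and let $Q\subset\bP^{n+1}$ be a smooth quadric. Let $B$ be the space of
$n\times(n+2)$ matrices, and put
\[
Y=\{(M,[v])\in B\times Q\mid Mv=0\}.
\]
This is a vector bundle over $Q$ with determinant $\cO_Q(-n)=\omega_Q$, so $\omega_Y$ is
trivial. The fibre over $M$ is $Q\cap\bP(\Ker M)$, which in general consists of two points. It
has dimension $j\geq1$ in two cases: $\Ker M$ has dimension $j+2$ and is not isotropic, or
$\Ker M$ has dimension $j+1$ and is isotropic. These loci have codimension $j(j+2)$ and
$j^2-1+\binom{j+2}{2}$ in $B$, and both numbers are at least $2j+1$. So we obtain a flop of
relative dimension $n$ with $\dim Y\times_XY=\dim Y$, and the fibre product induces an
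equivalence.
\end{example}

\begin{example}\label{E:GM}
Let $V=\bC^5$, and let $F\subset\mathrm{Gr}(2,V)$ be a general Gushel--Mukai threefold, that
is, the intersection of the Grassmannian with two hyperplanes and a quadric. We have
$\omega_F=\cO_F(-1)$ and $h^{1,2}(F)=10$, see \cite{IP}. Let $Y$ be the total space of the
tautological subbundle $\cU|_F$, and let $g:Y\to V$ be the natural map. As
$\det\cU|_F=\omega_F$, the fivefold $Y$ has trivial canonical bundle.

The fibre over $0$ is $F$. The fibre over $v\neq0$ is cut out in $\bP(V/\bC v)=\bP^3$ by two
linear forms and a quadratic form, so $g$ has degree two. Among such triples of forms, those
with a zero locus of dimension $\geq1$ have codimension $3$, and those with a zero locus of
dimension $\geq2$ have codimension $8$. For each $v$, restriction from the Grassmannian is a
surjective linear map onto the space of triples. Hence, for general $F$, the fibres over
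$V\setminus\{0\}$ have dimension at most one, and they are finite outside a cone of dimension
at most two. So $g$ contracts no divisor, and Theorem~\ref{T:main} applies.

This flop has relative dimension three. Since $\dim F\times F=6>5$, the kernel of $\Phi^{-1}$
is not a sheaf. Moreover \emph{$Y$ has no tilting generator}. Otherwise the Hochschild
homology of $Y$ would be that of an ordinary algebra, and would vanish in negative degrees. But
by the Hochschild--Kostant--Rosenberg decomposition $HH_{-1}(Y)$ contains
$H^2(Y,\Omega^1_Y)$. This group contains $H^2(F,\Omega^1_F)\neq0$, because $F$ is a retract of
$Y$.
\end{example}

\section{Relative dimension two and arbitrary multiplicity}\label{S:two}

\begin{numero}{\bf Assumptions.}\label{Ass4}
In this section $X$ is a normal Gorenstein variety of dimension $d$, and $f:Y\to X$ and
$f^+:Y^+\to X$ are small projective resolutions whose fibres have dimension at most two. Both
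are crepant, and $X$ has rational singularities. We put $Z=Y^+\times_XY$, with projections
$q:Z\to Y^+$ and $p:Z\to Y$, and we \emph{assume that $Z$ is reduced and Cohen--Macaulay}. We
study the functor
\[
F=p_*q^*:D^b(Y^+)\longrightarrow D^b(Y).
\]

By smallness, the locus in $X$ over which $f$ or $f^+$ has fibres of dimension $k\in\{1,2\}$
has dimension at most $d-2-k$. It follows that $Z$ and $Y^+\times_XY^+$ have dimension $d$.
Being connected and Cohen--Macaulay, $Z$ has pure dimension $d$. The convolution of
correspondences \cite[\S2.7]{CG} defines a $d$-dimensional cycle $[Z]^t\circ[Z]$ on
$Y^+\times_XY^+$.
\end{numero}

The complex $\cG=(f^+\times f)^*\cO_{\Delta_X}$ is the kernel of $f^*f^+_*$. It lies in
degrees $\leq0$ and its $H^0$ is $\cO_Z$. So there is a distinguished triangle of complexes
supported on $Z$
\begin{equation}\label{E:G}
\cG\longrightarrow\cO_Z\longrightarrow\mathcal{C}\xrightarrow{+}\,,\qquad
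\mathcal{C}\in D^{\leq-2}(Y^+\times Y).
\end{equation}

\begin{lemma}\label{L:push}
We have $q_*\cO_Z=\cO_{Y^+}$ and $q_*\omega_Z\cong\omega_{Y^+}$.
\end{lemma}
\begin{proof}
Push \eqref{E:G} forward to $Y^+$. The first term becomes $f^{+*}f_*\cO_Y=\cO_{Y^+}$. The
third term lands in degrees $\leq0$, because the fibres of $q$ have dimension at most two.
Hence $q_*\cO_Z$ is a sheaf. The fibres of $q$ are connected and $Z$ is reduced, so the Stein
factorization of $q$ is an integral scheme, finite and birational over the normal variety
$Y^+$. This proves the first formula. The second follows by Grothendieck duality, since $Z$ is
Cohen--Macaulay of pure dimension $d$.
\end{proof}

\begin{lemma}\label{L:ampl}
For closed points $w,w'\in Y^+$ we have $\Hom^i(F\cO_{w'},F\cO_w)=0$ unless $0\leq i\leq d$.
\end{lemma}
\begin{proof}
The supports of the two objects are disjoint unless $f^+(w)=f^+(w')$. So we may shrink $X$ and
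suppose that $\omega_X$ is trivial; then so are $\omega_Y$ and $\omega_{Y^+}$. Since $Z$ is
Cohen--Macaulay of codimension $d$, both adjoints of $F$ are given by
\[
F'=q_*(p^*(-)\otimes\omega_Z).
\]
This formula defines $F'$ on the whole of $D(Y)$, and it shows that
$F'(D^{\leq-2}(Y))\subset D^{\leq0}(Y^+)$.

Put $x=f^+(w)$. Restricting \eqref{E:G} to $\{w\}\times Y$ gives a distinguished triangle
\[
f^*\cO_x\longrightarrow F\cO_w\longrightarrow C\xrightarrow{+}\,,\qquad C\in D^{\leq-2}(Y).
\]
By the projection formula and Lemma~\ref{L:push} we have
$F'f^*\cO_x\cong f^{+*}\cO_x\otimes q_*\omega_Z\in D^{\leq0}(Y^+)$. Therefore
$F'F\cO_w\in D^{\leq0}(Y^+)$. As $Y^+$ is smooth of dimension $d$, the group
\[
\Hom^i(F\cO_{w'},F\cO_w)\cong\Hom^i(\cO_{w'},F'F\cO_w)
\]
vanishes for $i>d$. Both $F\cO_w$ and $F\cO_{w'}$ have proper support, so the vanishing for
$i<0$ follows by Serre duality after exchanging $w$ and $w'$.
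\end{proof}

\begin{theorem}\label{T:two}
Under the assumptions \ref{Ass4}, the functor $F$ is an equivalence if and only if
$[Z]^t\circ[Z]=[\Delta_{Y^+}]$. This identity holds whenever the locus in $X$ over which $f^+$
has two-dimensional fibres has codimension at least five.
\end{theorem}
\begin{proof}
Both the identity of cycles and the invertibility of the unit and counit of $F$ are local on
$X$. So we may suppose that $\omega_X$ is trivial. Let $\Theta\in D^b(Y^+\times Y^+)$ be the
kernel of $F'F$. It is supported on $Y^+\times_XY^+$, which has codimension $d$.

The derived fibre of $\Theta$ at $(w,w')$ is $\RHom(F\cO_{w'},F\cO_w)[d]$. By
Lemma~\ref{L:ampl}, $\Theta$ is therefore locally a complex of free modules in degrees
$[-d,0]$. Hence $\Theta$ and $\Theta^\vee[d]$ both lie in degrees $\leq0$. The duality
$(-)^\vee[d]$ takes complexes in degrees $\leq0$, supported in codimension $\geq d$, to
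complexes in degrees $\geq0$. So $\Theta$ and $\Theta^\vee[d]$ are both sheaves, which means
that $\Theta$ is a Cohen--Macaulay sheaf of pure dimension $d$.

Taking support cycles commutes with convolution; this is the top degree part of the
Riemann--Roch theorem for convolution \cite[\S5.11]{CG}. Both $\cO_Z$ and $\omega_Z$ have cycle
$[Z]$, so the cycle of $\Theta$ is $[Z]^t\circ[Z]$. If $F$ is an equivalence, then
$\Theta\cong\cO_\Delta$ and the identity follows.

Conversely, suppose that the cycle of $\Theta$ is $[\Delta]$. The only associated point of
$\Theta$ is then the generic point of $\Delta$, where it has length one. Thus $\Theta$ is a
maximal Cohen--Macaulay $\cO_\Delta$-module of rank one, that is, a line bundle on $\Delta$.
The unit $\cO_\Delta\to\Theta$ is an isomorphism over the smooth locus of $X$, hence in
codimension one, hence everywhere. So $F$ is fully faithful. Its two adjoints agree and
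$D^b(Y)$ is indecomposable, so $F$ is an equivalence by \cite[\S3]{Br1}.

Finally, suppose that two-dimensional fibres of $f^+$ occur only in codimension at least five.
Then $\Delta$ is the only $d$-dimensional component of $Y^+\times_XY^+$. Its coefficient in
$[Z]^t\circ[Z]$ is $1$, as one sees over the smooth locus of $X$.
\end{proof}

\appendix

\section{Kernels over a base}\label{A:kernels}

\begin{numero}
For varieties $V$ and $W$, the assignment $\cK\mapsto\Phi_\cK$ is an equivalence between
$D(V\times W)$ and the $\infty$-category of $\bC$-linear colimit preserving functors
$D(V)\to D(W)$. Composition of functors corresponds to convolution of kernels \cite{BFN}.
\end{numero}

\begin{numero}\label{A:def}
Let $V$ and $W$ be projective over $X$, and let $U\to X$ be \'etale and quasi-projective. A
\emph{kernel over $U$ from $V$ to $W$} is an object of $D(V_U\times W_U)$ whose cohomology is
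supported on the closed set $V_U\times_UW_U$.

The \'etale morphism $V_U\times W_U\to V_U\times W$ maps $V_U\times_UW_U$ isomorphically onto
$V_U\times_XW$, and the former is open and closed in the preimage of the latter. By excision
\cite[\S2.6]{TT}, direct image identifies kernels over $U$ with objects of $D(V_U\times W)$
supported on $V_U\times_XW$. In this form kernels can be pulled back along an \'etale morphism
$u:U'\to U$, and they satisfy \'etale descent because quasi-coherent complexes do.

Explicitly, the restriction $\cK_{U'}$ is the direct summand, supported on
$V_{U'}\times_{U'}W_{U'}$, of the pull-back of $\cK$ to $V_{U'}\times W_{U'}$. So it can
equally be computed by pulling back in the second factor.
\end{numero}

\begin{lemma}\label{L:app}
Let $\cK$ be a kernel over $U$ and let $u:U'\to U$ be \'etale. We denote also by $u$ the base
changes of $u$.
\begin{enumerate}
\item $\Phi_{\cK_{U'}}u^*\cong u^*\Phi_\cK$ and $u_*\Phi_{\cK_{U'}}\cong\Phi_\cK u_*$.
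\item Restriction commutes with convolution. Being bounded and coherent, and having a bounded
coherent inverse over $U$, are \'etale local properties of $\cK$.
\item For a closed point $x'\in U'$, the functor $u_*$ is a $t$-exact equivalence between
objects supported over $x'$ and objects supported over $u(x')$. For $f$ as in \ref{Ass1}, it
identifies the corresponding parts of the classes $\pD{p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For the first formula, regard $\cK_{U'}$ as the pull-back of $\cK$ to $V_U\times W_{U'}$
and use flat base change. For the second, regard it as the pull-back to $V_{U'}\times W_U$ and
use the projection formula.

(2) The convolution $\cK_2\circ\cK_1$ is obtained by applying $\Phi_{\cK_2}$ to the second
variable of $\cK_1$. This operation commutes with pull-back in the first variable. By the
argument for the second formula of (1), it also commutes with the identifications of
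\ref{A:def}. This proves the first statement. Boundedness and coherence are \'etale local. An
inverse is unique up to a contractible space of choices, so local inverses descend.

(3) The first statement is excision. The second holds because $u_*$ commutes with $f_*$ and,
by flat base change, with $f^*$.
\end{proof}

\end{document}
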